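# Oscillatory motions in the three-body problem have full Hausdorff dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every choice of three positive masses, in the plane and in space, the solutions of the Newtonian three-body problem that oscillate in both time directions form a set of full Hausdorff dimension. The same holds for complete capture.

## 1. Results

A collision-free solution of the three-body problem belongs to $OS^\pm$ (*oscillatory*) if, as $t\to\pm\infty$, the largest mutual distance has infinite upper limit and finite lower limit. It belongs to $B^\pm$ if the distances stay bounded. It belongs to $HE^\pm$ if one body leaves a bounded binary with positive limiting speed. Alekseev [1] conjectured, with attribution to Kolmogorov, that oscillatory motions have measure zero.

**Previous work.** Oscillatory motions were found by Sitnikov [13] in a restricted problem, and by Alekseev [1] and Moeckel [11] for certain positive masses. Guardia, Martín, Paradela and Seara [7] proved that they exist in the planar problem whenever the masses are not all equal; see also [9].

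The best results on their abundance are due to Gorodetski and Kaloshin [6]; see also Garrido, Martín and Paradela [5]. They give full Hausdorff dimension for two *restricted* models, the Sitnikov problem and the planar circular problem, for Baire generic parameters in certain open sets. Both models reduce to maps of a surface. To my knowledge, full dimension was not known for any triple of positive masses.

**Theorem 1.** *Let $m_0,m_1,m_2>0$ be arbitrary. In the planar and in the spatial three-body problem, $OS^-\cap OS^+$ has full Hausdorff dimension in every negative level of the barycentric energy. In phase space it has dimension $12$ and $18$ respectively.*

**Theorem 2.** *The same holds for $HE^-\cap B^+$, $HE^-\cap OS^+$ and $B^-\cap OS^+$.*

Equal masses are included. The sets in Theorem 2 are classically known to have measure zero (see the table in [6]). The measure of $OS^-\cap OS^+$ is not decided here.

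**Method.** The key idea is De Simoi's [3], who used it for the escaping orbits of a bouncing ball, building on Dolgopyat [4]. Iterate a curve of initial conditions, and at each step keep only the phases at which the kick has a desired sign. If a fixed proportion survives while the expansion tends to infinity, the dimension of the survivors tends to one.

Here the ball is the third body, on a nearly parabolic orbit with large angular momentum, and the oscillating wall is the binary. A passage changes the energy by an exponentially small amount $\varepsilon$, and the expansion is roughly $\varepsilon^{-3/2}$. The new difficulty is that the eccentricity and inclination of the binary also drift. We show that the single phase can steer all three actions.

I also use exponential averaging [12], the hierarchical regime and complex-time approach of [7, 8], and sparse excursions as in [6]. Steering an action by a choice of phases also appears in [2].

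**Conventions.** We treat the spatial problem; for the planar one, delete the variable $Z_2$. The masses are fixed and $G$ is a large parameter. The constants $c,C$, and those implicit in $O(\cdot)$, $\lesssim$, $\asymp$, do not depend on $G$. Domains shrink by constant factors when Cauchy estimates are used. We write $\tilde O(x)$ for a function bounded by $G^Cx$ together with the finitely many derivatives we need.

## 2. Coordinates

Let $q$ and $r\mathbf n$, with $|\mathbf n|=1$, be the inner and outer Jacobi vectors. Choose units and rescale $r$ so that both reduced masses are $1$ and the inner potential is $-1/|q|$. By the scaling symmetry it suffices to treat the energy level $-1/2$. Let the total angular momentum have length $G+1$.

We use Jacobi's elimination of the node. Let $(\Lambda,\ell,G_1,g)$ be the Delaunay variables of the binary. Let $p$, $G_2$, $\psi$ be the outer radial momentum, angular momentum and polar angle. Both $g$ and $\psi$ are measured from the same nodal direction. Put
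$$\theta=\ell+g-\psi,\qquad Z_1=\sqrt{\Lambda-G_1}\,e^{i(g-\psi)},\qquad Z_2=\sqrt{G_1+G_2-G-1}\,e^{-i\psi}.$$
Then $\{\theta,\Lambda\}=\{r,p\}=1$, $\{Z_j,\bar Z_j\}=-i$, and $G_2=G+1-\Lambda+Z\cdot\bar Z$.

In complex domains $Z$ and $\bar Z$ are independent. We write $W=(Z,\bar Z)$, and $\omega$ for the symplectic form in $W$. With $u=1/r$ and $h(\Lambda)=-1/(2\Lambda^2)$, the Hamiltonian is
$$H=h(\Lambda)+H_2+V,\qquad H_2=\tfrac12p^2+\tfrac12G_2^2u^2-Mu,$$
$$V=-\sum_{l\ge2}\mu_lu^{l+1}|q|^lP_l(q\cdot\mathbf n/|q|).$$
Here $M>0$, the $P_l$ are the Legendre polynomials, and $\mu_l$ is a positive multiple of $m_1m_0^l+m_0(-m_1)^l$. Thus $\mu_2,\mu_4>0$ for all masses.

Let $v_1$ be the true anomaly of the binary and $\xi_\pm=|q|e^{\pm i(v_1+g-\psi)}$. These are analytic functions of $(\theta,\Lambda,Z_1,\bar Z_1)$ near circular orbits. The mutual inclination $\gamma$ satisfies
$$\sin^2(\gamma/2)=\beta Z_2\bar Z_2,\qquad \beta=\frac{2G+2+Z_2\bar Z_2}{4G_1G_2}.$$
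Consequently
$$|q|^2=\xi_+\xi_-,\qquad 2q\cdot\mathbf n=(1-\beta Z_2\bar Z_2)(\xi_++\xi_-)+\beta(\bar Z_2^2\xi_++Z_2^2\xi_-).\tag{1}$$
So $V/u^3$ is holomorphic and uniformly bounded for $|\operatorname{Im}\theta|,|\Lambda-1|,|W|,|u|\le c$. The flow is reversed by
$$\mathcal R:(\theta,p,Z,\bar Z)\mapsto(-\theta,-p,\bar Z,Z).$$

**Lemma 1.** *At $\Lambda=1$, $\bar Z=0$, write $V=\sum V_{l,k,\nu}u^{l+1}e^{ik\theta}Z^\nu$. Only terms with $k+|\nu|\le l$, $k+|\nu|\equiv l\pmod 2$ and $\nu_2$ even occur. The coefficients $V_{2,1,(1,0)}$, $V_{4,1,(3,0)}$ and $V_{4,1,(1,2)}$ are bounded away from zero.*

*Proof.* Let $\mathsf e$ and $\mathsf u$ be the eccentricity and the eccentric anomaly, and put $y=\mathsf e\,e^{-i\mathsf u}/2$. On $\bar Z_1=0$ we have $\mathsf e\,e^{i\mathsf u}=0$, and Kepler's formulas become
$$ye^{-y}=m:=Z_1e^{-i\theta}/\sqrt2,\qquad \xi_+=e^{i\theta}e^{-y}(1-y)^2,\qquad \xi_-=e^{-i\theta}e^y.$$
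All monomials of $\xi_\pm$ have $k+|\nu|=\pm1$, so (1) gives the first claim. It also shows that the terms with $k+|\nu|=l$ form a nonzero constant multiple of $\mu_l(\xi_++\beta Z_2^2\xi_-)^l$.

By Lagrange inversion, $[m^n]\Phi(y)=[y^n]\,\Phi(y)(1-y)e^{ny}$. Up to factors bounded away from zero, the three coefficients are therefore
$$[y]\,e^{-y}(1-y)^5=-6,\qquad [y^3]\,e^{-y}(1-y)^9=-\tfrac{374}3,\qquad [y]\,e^{-y}(1-y)^7=-8.\qquad\square$$

## 3. Averaging

Put
$$U=G^2u,\qquad P=Gp,\qquad \sigma_*=\frac{G^3}{3M^2},\qquad \Xi=\max(|u|^{3/2},|pu|,G|u|^2).$$
Angle brackets denote the mean over $\theta$.

**Lemma 2.** *(a) On $\Xi\le c$, a canonical change of variables replaces $V$ by $\bar V+R$, where $\bar V=\langle V\rangle+O(|u|^3\Xi)$ is independent of $\theta$ and $R=O(|u|^3\Xi^{10})$. The new action $J$ satisfies*
$$J-\Lambda=O(|u|^3),\qquad \dot J=O(|u|^3\Xi^{10}).\tag{2}$$

*(b) There is $U_0>0$ such that, on the far region $|U|\le U_0$, $|P|\le1$, a further canonical change gives $R=O(e^{-99\sigma_*}|U|^{100})$. It moves $(\theta,\Lambda,W,U,P)$ by $O(G^{-30})$ and changes $\bar V$ by $O(G^{-30}|U|^3)$.*

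*Both changes are real, exact, holomorphic across $u=0$, and commute with $\mathcal R$.*

*Proof.* Treat $u$, $a=pu$, $b=Gu^2$ as independent variables of weights $2/3,1,1$. The order of a function is the least weight in its Taylor series. We have $\{u,a\}=-u^3$, $\{b,a\}=-2u^2b$ and $\{u,b\}=0$. The bracket with $K=p^2/2+G^2u^2/2-Mu$ is the derivation
$$u\mapsto-ua,\qquad a\mapsto b^2-a^2-Mu^3,\qquad b\mapsto-2ab,$$
which raises order by one. Moreover $H_2-K=b(G_2-G)+u^2(G_2-G)^2/2$ has order one. In these variables none of these expressions depends on $G$.

Start with $\bar V=0$ and $R=V$. At each step solve $h'\partial_\theta\chi=R-\langle R\rangle$ with $\langle\chi\rangle=0$, and compose with the time-one map of the Hamiltonian flow $\phi^s$ of $\chi$. This replaces $\bar V$ by $\bar V+\langle R\rangle$, and $R$ by
$$R_+=\int_0^1\{H_2+\bar V+sR+(1-s)\langle R\rangle,\chi\}\circ\phi^s\,ds.$$
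Divisibility by $u^3$ is preserved, and the order of the remainder rises by at least one. Each $\chi$ is real and odd under $\mathcal R$.

Rescale the polydisc $\Xi\le\Xi_1$ to unit size, and shrink all widths by $\lambda$ at each step. The rescaled brackets are bounded. If $\|\bar V\|+\|R\|=O(\Xi_1^2)$ and $\Xi_1\le c\lambda$, the flow moves points by $O(\|R\|/\lambda)$, and
$$\|R_+\|\le C(\Xi_1/\lambda+\Xi_1^2/\lambda^2)\|R\|\le\|R\|/2.$$

Ten steps with fixed $\lambda$ give (a). Then take $N=\lceil100\sigma_*\rceil$ more steps with $\Xi_1\asymp\lambda\asymp1/N$, starting from a remainder $O(G^{-36})$. For small $U_0$ the final remainder is bounded on $|U|\le eU_0$, $|P|\le1$, and it is divisible by $U^N$. The Schwarz lemma gives (b). $\square$

Dropping $R$ gives the *truncated flows*. In them $\Lambda$ is constant and $(U,P,W)$ evolves independently of $\theta$.

## 4. Sections and the passage through apocentre

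The reference parabola is
$$r=\frac{G^2}{2M}(1+s^2),\quad p=\frac{Gs}r,\quad t=\frac{G^3}{2M^2}\Big(s+\frac{s^3}3\Big),\quad w=\frac{1+is}{1-is},\quad \Theta=t+i\log w.$$
Along it $\theta-\Theta$ is constant.

Fix $s_1$ so large that the complex times with $|t\mp t(s_1)|\le2\sigma_*$ give points well inside the far region. Adjust $s_1$ by $O(G^{-3})$ so that $\Theta_1=\Theta(s_1)\in2\pi\mathbb Z$. For a large constant $\kappa$, fixed in §5, put
$$\sigma=\sigma_*-\tfrac32\log G-\kappa,\qquad\varepsilon=e^{-\sigma}.$$

In the coordinates of Lemma 2(b), let $\Sigma^\pm$ be the section $p=\pm p(s_1)$ of the energy level near the point $s=\pm s_1$. It has coordinates $(\theta,Y)$, where $Y=(E,W)$ and $E=1-\Lambda$. We use the complex domains
$$\mathcal B=\{|E|\le cG^{-2},\ |W|\le c\},\qquad \mathcal B'=\{|E|\le cG^{-6},\ |W|\le cG^{-3/2}\}.$$

In the time $dv=G_2u^2dt$, the truncated equations for $(U,P,W)$ are holomorphic across $U=0$:
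$$\frac{dU}{dv}=-P+O(G^{-1}),\quad \frac{dP}{dv}=U-M+O(G^{-1}),\quad \frac{dZ}{dv}=-iZ+O(G^{-3}).\tag{3}$$
The truncated flow of Lemma 2(b), from $\Sigma^+$ to $\Sigma^-$ through the far region, thus defines a holomorphic map $Y\mapsto A(Y)$ on $\mathcal B$. Similarly, one full revolution of the truncated flow of Lemma 2(a), starting at $p=-p(s_1)$, defines a map $\Pi^0$. Both maps preserve $E$. They preserve $\omega$ for real $E<0$, and hence for all $E$.

**Lemma 3.** *On $\mathcal B$, $\Pi^0=\mathrm{id}+O(G^{-3})$. Up to errors $O(G^{-5})$, it fixes $W=0$ and has linear part $Z_j\mapsto e^{-i\alpha_j}Z_j$ there, where*
$$\alpha_1=-\tfrac32\pi\mu_2MG^{-3}(1-1/G),\qquad \alpha_2=\tfrac32\pi\mu_2MG^{-3}(1+2/G).$$

*Proof.* If $\bar V=0$, then $(U,P)$ is a harmonic oscillator of period $2\pi$ in $v$. The term $\bar V$ and the variation of $G_2$ perturb it by $O(G^{-4})$. With (3), this proves the first claim.

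Write $\bar V=u^3(Q(W)+O(G^{-2}))$, where $u^3Q$ is the mean quadrupole term at $\Lambda=1$. Dropping the error changes the map by $O(G^{-5})$. The function $Q$ is even in each pair $(Z_j,\bar Z_j)$. Averaging also over $\psi$ gives, to second order,
$$-\tfrac{\mu_2}4\big(1+\tfrac32\mathsf e^2-\tfrac32\gamma^2\big)=Q_0+Q_1Z_1\bar Z_1+Q_2Z_2\bar Z_2,$$
with $Q_0=-\mu_2/4$, $Q_1=3Q_0$ and $Q_2=-3(1+1/G)Q_0$. The other quadratic terms of $Q$ are multiples of $Z_j^2$ and $\bar Z_j^2$.

On the invariant set $W=0$ we have $u_{vv}+u=(M-3Q_0u^2)/G_2^2$. Its period is $2\pi-6\pi MQ_0G^{-4}+O(G^{-6})$. Also $\oint u\,dv/G_2=2\pi MG^{-3}+O(G^{-6})$. The terms $Z_j^2,\bar Z_j^2$ contribute only $O(G^{-6})$ to the linearization, because $\oint ue^{2iv}dv=0$ on a Kepler orbit. Hence $\alpha_j=2\pi MG^{-3}(Q_j-3Q_0/G)$. $\square$

The next lemma describes the true passage through apocentre, however long it is.

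**Lemma 4.** *Let $\theta^+,\theta^-,W$ be real, with $\Delta=\theta^--\theta^+\ge1/\varepsilon$ and $|W|\le c$. There is $E=\mathcal E(\theta^+,\theta^-,W)$ such that the true orbit of $(\theta^+,E,W)\in\Sigma^+$ reaches $\Sigma^-$ at the lifted angle $\theta^-$, with*
$$Y^-=A(E,W)+O(\varepsilon^{10}).$$
*The error is bounded in $C^1$ as a function of $(\theta^+,\theta^-,W)$. On this arc $\max r\asymp\Delta^{2/3}$. Up to additive errors $O(\varepsilon^{10})$,*
$$-\mathcal E\asymp\Delta^{-2/3},\quad \partial_{\theta^-}\mathcal E\asymp\Delta^{-5/3},\quad \partial_{\theta^+}\mathcal E=O(\Delta^{-5/3}),\quad \partial_W\mathcal E=O(\Delta^{-2/3}).$$

*Proof.* Put $\chi=p^2/2+h(\Lambda)+1/2$. In the far region the energy relation gives $u\asymp\chi$, and $p$ decreases. With $p$ as time,
$$\frac{dY}{dp}=\mathcal X(p,Y)+O(\varepsilon^{90}\chi^{50}),\qquad \frac{d\theta}{dp}=-\frac{b(p,Y)}{\chi^2}+O(\varepsilon^{90}\chi^{50}).\tag{4}$$
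The main terms are those of the truncated flow. The $E$-component of $\mathcal X$ vanishes, $b\asymp1$, $\partial_Wb=O(1)$ and $\partial_Eb=O(G^2)$. The error bounds hold with first derivatives.

On each half of the arc, prescribe $Y=Y_a=(E_a,W_a)$ at $p=0$, with $-\sqrt\varepsilon\le E_a<0$, and prescribe $\theta=\theta^\pm$ on $\Sigma^\pm$. Let $(Y_0,\theta_0)$ be the truncated solution and $\chi_0$ its value of $\chi$. Consider corrections $(y,\vartheta)$ in the ball
$$\sup|y|\chi_0^{-10}+\sup|\vartheta|\le\varepsilon^{80}.$$
Insert such a correction in the error terms of (4). Solve the first equation starting from $p=0$, and then the second starting from the section.

Since $\chi_0$ increases with $|p|$, Gronwall's inequality in the scaled variables gives new corrections $y=O(G^C\varepsilon^{90}\chi_0^{50})$ and $\vartheta=O(G^C\varepsilon^{90})$. The same estimate shows that this operator has Lipschitz constant $O(G^C\varepsilon^{90})$. Its derivatives in $(Y_a,\theta^\pm)$ obey the same bound, because the factor $\chi_0^{50}$ absorbs $\partial\theta_0=O(G^C\chi_0^{-3})$. So the fixed point is $O(\varepsilon^{80})$ in $C^1$, uniformly as $E_a\to0$.

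The two halves match at $p=0$ exactly when
$$\Delta=T(Y_a)+O_{C^1}(\varepsilon^{80}),\qquad T=\int b\,\chi_0^{-2}\,dp.$$
Since $\chi_0\asymp p^2+|E_a|$, we have $T\asymp|E_a|^{-3/2}$, $\partial_ET\asymp|E_a|^{-5/2}$ and $\partial_WT=O(T)$. Solve for $E_a$ by monotonicity. Finally, use the value of $W$ on $\Sigma^+$ as parameter in place of $W_a$; by (3) this change is close to a rotation. As $E=E_a+O_{C^1}(\varepsilon^{80})$, the claims follow. $\square$

## 5. The passage through pericentre

Let $S:\Sigma^-\to\Sigma^+$, $(\theta,Y)\mapsto(\theta^+,Y^+)$, be the true passage through pericentre. Put $f=E^+-E$.

**Proposition 5.** *There is a holomorphic map $\bar S$ on $\mathcal B$, real on real points and preserving $E$, with $A\circ\bar S=\Pi^0+O(G^{-10})$ and the following properties.*

*(i) On the real part of $\mathcal B'$,*
$$\theta^+=\theta+\theta_0(Y)+\tilde O(\varepsilon),\qquad Y^+=\bar S(Y)+2\operatorname{Re}(S_1(Y)e^{i\theta})+\tilde O(\varepsilon^2),$$
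*where $\theta_0=\tilde O(1)$ and $S_1=\tilde O(\varepsilon)$. On this set, at fixed $E$, $\bar S^*\omega-\omega=\tilde O(\varepsilon^2)$.*

*(ii) The $E$-component $F_0$ of $S_1$ is holomorphic and $O(\varepsilon G^{-3/2})$ on $\mathcal B'$. At $E=0$,*
$$F_0=\varepsilon\,(a_1Z_1+O(G^{-2})),\qquad|a_1|\asymp1.\tag{5}$$
*If also $\bar Z=O(G^{-2})$, then with $\zeta=G^{3/2}Z$,*
$$F_0/\varepsilon=G^{-3/2}\mathcal P_2(\zeta)+G^{-2}\mathcal P_3(\zeta)+G^{-5/2}\mathcal P_4(\zeta)+O(G^{-11/4}).\tag{6}$$
*Here $\mathcal P_l$ is a polynomial of degree at most $l-1$ with bounded coefficients. The coefficients of $\zeta_1$ in $\mathcal P_2$, and of $\zeta_1^3$ and $\zeta_1\zeta_2^2$ in $\mathcal P_4$, are bounded away from zero.*

The proof uses an elementary fact.

**Periodization.** *Let $\Phi$ be holomorphic on $|\operatorname{Re}\tau|\le10$, $|\operatorname{Im}\tau|\le y$, with $|\Phi|\le B$ and $|\Phi(\tau+2\pi)-\Phi(\tau)|\le b$. On $|\operatorname{Im}\tau|\le y-1$, it differs by $O(by)$ from a $2\pi$-periodic holomorphic function of size $O(B)$.*

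To see this, apply Cauchy's formula with kernel $\frac12\cot\frac{\tau'-\tau}2$ on a rectangle of width $2\pi$ centred at $\operatorname{Re}\tau\in[-4,4]$. The vertical sides cancel up to $O(by)$. The horizontal sides can be moved to lie over $[-\pi,\pi]$ at a cost $O(b)$, and they then define a periodic function. Approximate periodicity covers the other values of $\operatorname{Re}\tau$.

### Step 1. Complex phases

Let $\tau$ be complex, $|\operatorname{Re}\tau|\le10$. Start from $(\tau-\Theta_1,Y)\in\Sigma^-$ and follow three legs:

1. the truncated far flow, in complex time, until the original angle $\theta$ equals $-\Theta_1$;
2. the true flow, with $\theta$ real, until $\theta=\Theta_1$;
3. the truncated far flow, in complex time, to $\Sigma^+$.

Call the result $\tilde S(\tau,Y)$. It is holomorphic where it is defined.

For real $\tau$ and $Y\in\mathcal B$, Lemma 2 and Gronwall's inequality show that all three legs follow the truncated flow of Lemma 2(a) within $O(G^{-10})$ in $(U,P,G^2E,W)$. Indeed $\Xi=O(G^{-3})$, the Lipschitz constant is $O(G^{-3})$, and the time is $O(G^3)$. Define $\bar S$ by keeping $E$ and averaging the $W$-component of $\tilde S$ over $\tau\in[-\pi,\pi]$. Then $A\circ\bar S=\Pi^0+O(G^{-10})$.

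On a complex $G^{-10}$-neighbourhood of the real data, legs 1 and 3 can be replaced by the true flow at a cost $O(\varepsilon^{90})$. So $S=\tilde S+\tilde O(\varepsilon^{90})$ on real data.

Replacing $\tau$ by $\tau+2\pi$ amounts to shifting $\theta$ by $2\pi$ and exchanging the true and truncated flows on two intervals of length $2\pi$ in the far region. On the domains used below, Cauchy estimates in $(\tau,Y)$ show that the resulting error is amplified by at most $G^C$. Hence $\tilde S-(\tau,0)$ is periodic up to $O(\varepsilon^{90})$.

### Step 2. Estimates up to $\theta=G$

Let $Y\in\mathcal B'$ and $-\sigma\le\operatorname{Im}\tau\le0$. The other sign follows by conjugation. Put
$$d_0=\sigma+\kappa+\operatorname{Im}\tau\ge\kappa,\qquad d=d_0+|\theta|=O(G^3).$$

On the parabola $u=M(1+w)^2/(2G^2w)$. There is a singularity at $t_*=i\sigma_*$, where
$$t-t_*=-2iG^3M^{-2}w^2(1+O(w)).\tag{7}$$
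Consider the region $|t|=O(G^3)$, $\operatorname{Im}t\ge-\sigma_*/2$, slit upwards from $t_*$. In it $|w|^2\asymp|t-t_*|/G^3$ and $|1+w|\asymp1$. For $|t-t_*|\ge2$ it follows that
$$\Theta-i(\sigma+\kappa)=t-t_*+O(\log|t-t_*|),\qquad d\Theta/dt=1+O(|t-t_*|^{-1}).$$
So for large $\kappa$, $\Theta$ is a coordinate on the parabola within distance $cd$ of $\theta-\tau$, and $|t-t_*|\asymp d$ there.

Extend $w$ to phase space by $1/w=G_2^2u/M-1-iG_2p/M$, and let $\Theta(w)$ be the same function of $w$ as on the parabola. Direct calculation gives
$$u=\frac{M^2(1+w)^2+2H_2G_2^2w^2}{2MG_2^2w},$$
$$\frac d{dt}\frac1w=-\frac{iG_2u^2}w+\frac{\dot G_2(2G_2u-ip)+iG_2\partial_rV}M.$$
The energy relation gives $H_2=O(|\Lambda-1|+|u|^3)$.

We argue by continuity along leg 2, under the assumptions
$$|\Theta(w)-\theta+\tau|\le cd,\qquad |W|\le c,\qquad |\Lambda-1|(1+d/G)\le c.\tag{8}$$
While they hold, $|w|\asymp(d/G^3)^{1/2}$, $|u|\asymp(Gd)^{-1/2}$, $p=O(G|u|)$ and $\Xi=O(1/d)$. Moreover,
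$$\dot w=iG_2u^2w\,(1+O(|u|/G^2)),\quad \dot\theta=\Lambda^{-3}-G_2u^2+O(|u|^3),\quad \dot Z=-iG_2u^2Z+O(|u|^3).$$
Put $z=wZ$ and $\bar z=\bar Z/w$, and let a prime denote $d/d\theta$. These formulas and (2) give
$$J'=O((Gd)^{-3/2}d^{-10}),\quad G_2'=O((Gd)^{-3/2}),\quad z'=O(G^{-3}d^{-1}),\quad \bar z'=O(d^{-2}),$$
$$(\Theta(w)-\theta)'=O\Big(\big(|\Lambda-1|+(Gd)^{-3/2}\big)(1+d/G)+|G_2-G|/G\Big).\tag{9}$$

On leg 1 the scaled Kepler motion is perturbed by $O(G^{-4})$. Let $Z^{\rm in}$ be the value of $Z$ on $\Sigma^-$, and $w_-$ the value of $w$ at $s=-s_1$. At the start of leg 2 we therefore have
$$\Theta(w)-\theta+\tau=O(G^{-1}),\qquad\Lambda-1=O(G^{-6}),\qquad G_2-G=O(G^{-3}),$$
together with $z=w_-Z^{\rm in}+O(G^{-3})$ and $\bar z=O(G^{-3/2})$. Integrating, as long as (8) holds,
$$z=w_-Z^{\rm in}+O(G^{-3}\log G),\qquad\bar z=O(1/\kappa),\qquad G_2-G=O(G^{-3/2}).\tag{10}$$
In particular $W=O(\kappa^{-1/2})$.

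For $\theta\le0$ we get $\Lambda-1=O((Gd)^{-3/2})$ and $G_2-G=O(G^{-3/2}d^{-1/2})$. So (9) is $O((Gd)^{-3/2}+G^{-5/2}d^{-1/2})$. Its integral is $O(G^{-1})$ over $[-\Theta_1,0]$ and $O(G^{-3/2})$ over $[-G,0]$.

For $0\le\theta\le G$ we get $\Lambda-1=O((Gd_0)^{-3/2})$, so (9) is $O(G^{-3/2})$.

These bounds improve (8) if $\kappa$ is fixed large enough and then $G$ is large. So the solution exists up to $\theta=G$. Let $\varphi(\tau,Y)=O(G^{-1})$ be the value of $\Theta(w)-\theta+\tau$ at $\theta=-G$. Then
$$\Theta(w)=\theta-(\tau-\varphi)+O(G^{-3/2}d)\qquad(|\theta|\le G).\tag{11}$$

For $\theta\le-G$ we have $|w|\gtrsim G^{-1}$. The estimates on that interval therefore also hold for initial data with $|Z|\le G^{-5/4}$, $|\bar Z|\le G^{-7/4}$, since still $Z\cdot\bar Z=O(G^{-3})$. Cauchy's estimate gives
$$\varphi(\tau,0,W)=\varphi(\tau,0,0)+O(G^{-5/4})\quad\text{if }Z=O(G^{-3/2}),\ \bar Z=O(G^{-2}).\tag{12}$$

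### Step 3. Continuation to $\Sigma^+$

Put $j(\tau,Y)=1-E-J|_{\theta=G}$. By Step 2 it is $O(G^{-3/2})$ on $|\operatorname{Im}\tau|\le\sigma$, it is $O(G^{-30})$ for real $\tau$, and it is periodic up to $O(G^{-13})$. Periodization and the decay of Fourier coefficients give
$$|j|\lesssim G^{-3/2}e^{|\operatorname{Im}\tau|-\sigma}+G^{-10}.$$

Now let $|\operatorname{Im}\tau|\le\sigma-\log G$. Then $j=O(G^{-5/2})$. For $\theta\ge G$ it follows that $\Lambda-1=O(G^{-5/2})$, so (9) is $O(G^{-1/2})$. Thus (8) persists to $\theta=\Theta_1$, and leg 3 is defined. Integrating $J'$ gives $f=j+O(G^{-12})$, where $f$ now refers to $\tilde S$.

Apply periodization to $\tilde S-(\tau,0)=O(G^3)$ on this narrower strip. On real data, $S-(\theta,0)$ is then the sum of its mean, a first harmonic of size $\tilde O(\varepsilon)$, and a remainder $\tilde O(\varepsilon^2)$.

The first Fourier coefficient of $f$ is $F_0=\frac1{2\pi}\int_{-\pi}^\pi fe^{-i\tau}d\tau$. Move the segment to $\operatorname{Im}\tau=\log G-\sigma$, replace $f$ by $j$, and move it again. We obtain
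$$F_0=\frac1{2\pi}\int_{[-\pi,\pi]-i(\sigma-1)}j\,e^{-i\tau}\,d\tau+O(\varepsilon G^{-10}).\tag{13}$$
In particular $F_0=O(\varepsilon G^{-3/2})$.

### Step 4. Proof of (i)

The integral of $\Lambda\,d\theta+p\,dr+\frac i2(\bar Z\cdot dZ-Z\cdot d\bar Z)$ over a circle $Y=\text{const}$ in $\Sigma^-$ equals its integral over the image circle. On both circles $p$ is constant. The oscillating parts of $\theta^+-\theta$ and $Y^+$ are $\tilde O(\varepsilon)$. Hence $\langle f\rangle=\tilde O(\varepsilon^2)$, which gives the expansion in (i).

Next restrict the identity $S^*(d\Lambda\wedge d\theta+\omega)=d\Lambda\wedge d\theta+\omega$ to fixed $(\theta,E)$, and average over $\theta$. The terms linear in the oscillating parts vanish. This leaves $\bar S^*\omega-\omega=\tilde O(\varepsilon^2)$.

### Step 5. Proof of (ii)

Take $E=0$ and $\operatorname{Im}\tau=1-\sigma$, and put $\tau'=\tau-\varphi$. By (2),
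$$j=\int_{-G}^G\partial_\theta V\,\frac{d\theta}{\dot\theta}+O(G^{-3}).$$
Replace the orbit by the parabola with $\Theta=\theta-\tau'$, and set $\Lambda=1$, $Z=w_-Z^{\rm in}/w$, $\bar Z=0$. By (10) and (11) the error is
$$O\Big(\int_{-G}^G(Gd)^{-3/2}\big(G^{-3/2}\log G+|w|\big)\,d\theta\Big)=O(G^{-3}\log G).$$

Now expand $V$ as in Lemma 1. The terms with $l\ge5$ contribute $O(G^{-3})$, and those with $k=0$ contribute nothing. For $k<0$, move the $\theta$-contour to the lower semicircle of radius $G$. There $u^3=O(G^{-3})$ and $e^{ik\theta}$ decays, so these terms contribute $O(G^{-3})$ in total.

Finitely many terms remain, with $2\le l\le4$, $k\ge1$ and $k+|\nu|\le l$. Put $\hat t=t-t_*$. By (7), up to factors $1+O(w)$,
$$w=G^{-3/2}(iM^2\hat t/2)^{1/2},\qquad u=\frac M{2G^2w},\qquad e^{i\theta}=\frac{e^{i(\tau'+t)}}w=\varepsilon e^{i\tau'}\,\frac{e^{-\kappa}e^{i\hat t}}{G^{3/2}w}.$$
Omitting these factors costs another $O(G^{-3}\log G)$. Extending the contour by upward vertical rays at both ends costs $O(G^{-3})$. Each integral then becomes Hankel's integral
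$$\int e^{ik\hat t}(i\hat t)^{-n}\,d\hat t=\frac{2\pi k^{n-1}}{\Gamma(n)}\ne0,\qquad n=\tfrac12(k+|\nu|+l+1).$$
With $\zeta=G^{3/2}Z^{\rm in}$, we conclude that
$$j=\sum_{l=2}^4G^{-(l+1)/2}\sum_{k\ge1,\ k+|\nu|\le l}c_{l,k,\nu}\,(\varepsilon e^{i\tau'})^k\zeta^\nu+O(G^{-3}\log G),\qquad|c_{l,k,\nu}|\asymp|V_{l,k,\nu}|.$$

Insert this in (13). Since $\varphi=O(G^{-1})$, Lemma 1 gives (5). If $\bar Z=O(G^{-2})$, then (12) lets us first replace $\varphi$ by $\varphi(\tau,0,0)$, at a cost $O(G^{-11/4})$. The sum is then a polynomial in $\zeta$, and Lemma 1 gives (6). $\square$

## 6. One phase controls three actions

Fix $0<\delta<1/200$ and put $\eta=\varepsilon^\delta$. Constants may now depend on $\delta$. Note that $G^C\eta\to0$ for every $C$.

### The actions

The map $A\circ\bar S$ preserves $\omega$ up to $O(G^{-10})$ on $\mathcal B$, and up to $\tilde O(\varepsilon^2)$ on the real part of $\mathcal B'$. Moser's proof of the Darboux theorem, with the radial primitive, corrects it by these same amounts to a real holomorphic map $\Pi$ that preserves $E$ and $\omega$. Lemma 3 holds for $\Pi$ too.

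It follows that $\Pi$ has a fixed point $W^*(E)=O(G^{-2})$, with frequencies $\alpha_j+O(G^{-5})$. For each fixed $k\in\mathbb Z^2\setminus\{0\}$, Lemma 3 gives
$$|e^{ik\cdot\alpha}-1|\asymp G^{-3}\ \text{ if }k_1\ne k_2,\qquad |e^{ik\cdot\alpha}-1|\asymp G^{-4}\ \text{ if }k_1=k_2.\tag{14}$$
So the linear part is diagonalized by a symplectic matrix $L=\mathrm{id}+O(G^{-1})$, and it is elliptic for real $E$.

Put $\Pi$ in Birkhoff normal form to a large fixed order depending on $\delta$, holomorphically in $|E|\le cG^{-2}$. The nonlinear terms are $O(G^{-3})$. The divisors for quadratic terms have $k_1\ne k_2$, so these terms are removed by a change with bounded coefficients. After rescaling the variables by $G^{-1/2}$, the remaining nonlinear terms are $O(G^{-4})$, at most of the size of the divisors. The later changes therefore have bounded coefficients in the rescaled variables. Hence the Birkhoff coordinates $(x,\bar x)$ satisfy
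$$W=W^*+L(x,\bar x)+O(G^{-3})\qquad\text{for }|x|,|\bar x|\lesssim G^{-3/2}.\tag{15}$$
In particular $(x,\bar x)-W=O(G^{-2})$. By Cauchy's estimate, $\partial_E(x,\bar x)=O(1)$ at fixed $W$.

Put $I_j=x_j\bar x_j$ and $I=(E,I_1,I_2)$. For real points with $|x_j|\le2\eta$, the map $\Pi$ is
$$x_j\mapsto e^{-i\alpha_j(I)}x_j+\tilde O(\varepsilon^2),$$
where the frequencies $\alpha(I)$ are real and still satisfy (14).

**Proposition 6.** *There is $\rho\in\{\eta,\eta^2\}$ such that the following hold on*
$$\mathcal U=\{Y\text{ real}:\ |E|\le\sqrt\varepsilon,\ \ \rho/2\le|x_j|\le2\rho\}.$$

*(a) There is $F=(F_0,F_1,F_2)$, with $|F|\le\varepsilon$, such that*
$$I(A(Y^+))-I(Y)=2\operatorname{Re}(F(Y)e^{i\theta})+\tilde O(\varepsilon^2).$$

*(b) $|F_0|\ge\varepsilon\eta^2$.*

*(c) Suppose $Y_0,\dots,Y_{24}\in\mathcal U$ and $Y_{n+1}=\Pi(Y_n)+O(G^C\varepsilon)$. Then $\max_n|v\cdot F(Y_n)|\ge\varepsilon\eta^7$ for every unit vector $v\in\mathbb R^3$.*

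*Proof.* (a) The expansion, with some $F_j=\tilde O(\varepsilon)$, follows from Proposition 5. To identify $F_j$, put $\Phi=I_j(A(Y^+))$. Since $S$ is symplectic, $\{\Phi,\Lambda\circ S\}=0$. Since $\Lambda=\Lambda\circ S+f$,
$$\partial_\theta\Phi=\{\Phi,\Lambda\}=\{\Phi,f\}=\{I_j,f\}+\tilde O(\varepsilon^2).$$
So we may take
$$F_j=(x_j\partial_{x_j}-\bar x_j\partial_{\bar x_j})F_0+F_0\,\partial_EI_j.\tag{16}$$
This is holomorphic and $O(\varepsilon G^{-3/2})$ on $\mathcal B'$.

In (b) and (c) we may evaluate $F$ at $E=0$, at a cost $O(G^C\varepsilon^{3/2})$.

(b) Let $c_0$ be the value of $F_0$ at the fixed point. By (5), (15) and Cauchy's estimate, $|F_0-c_0|\asymp\varepsilon\rho$ on $\mathcal U$. Choose $\rho=\eta^2$ if $|c_0|\ge\varepsilon\eta^{3/2}$, and $\rho=\eta$ otherwise.

(c) Restrict to the complex subspace $\bar x=0$. By (15), $\bar Z=O(G^{-2})$ there, so (6) applies. The affine part of (15) preserves the degrees of the $\mathcal P_l$ and changes their coefficients by $o(1)$. The nonlinear part changes $F_0$ by $O(\varepsilon G^{-3})$. The last term of (16) is $F_0x_j\partial_E\bar x_j=O(\varepsilon G^{-3})$.

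Hence, for $\nu=(1,0),(3,0),(1,2)$, the Taylor coefficient of $x^\nu$ in $F$ is
$$c_\nu\big((1,\nu_1,\nu_2)+o(1)\big),\qquad|c_\nu|\gtrsim\varepsilon.$$
The vectors $(1,1,0)$, $(1,3,0)$, $(1,1,2)$ are independent. So one of these three coefficients of $v\cdot F$ has modulus $\gtrsim\varepsilon$.

On the real torus $I=I(Y_0)$, replace $v\cdot F$ by its Taylor polynomial of degree three. The error is $O(G^C\varepsilon\rho^4)$. The result is a trigonometric polynomial in the $25$ modes $|k_1|+|k_2|\le3$. The modes $(3,0)$ and $(1,2)$ each come from a single monomial. The mode $(1,0)$ comes from $x_1$, up to $O(G^C\varepsilon\rho^3)$. So some Fourier coefficient has modulus $\gtrsim\varepsilon\rho^3$.

The $Y_n$ follow the rotation of this torus up to $O(G^C\varepsilon)$. By (14), the $25$ numbers $e^{-ik\cdot\alpha}$ are $cG^{-4}$-separated, so their Vandermonde matrix has an inverse of norm at most $G^C$. Therefore
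$$\max_n|v\cdot F(Y_n)|\ge G^{-C}\varepsilon\rho^3\ge\varepsilon\eta^7.\qquad\square$$

## 7. The Cantor set

We construct the future and the past simultaneously, turning the past into a forward orbit by means of $\mathcal R$. Put
$$D=\varepsilon\eta^{-11},\qquad\mathcal Q=[0,4\pi]^2.$$
A *plaque* is a map
$$\mathcal Q\ni\vartheta\mapsto\big((\vartheta_1,Y_1(\vartheta)),\ (\vartheta_2,Y_2(\vartheta))\big)\in\Sigma^-\times\Sigma^-$$
in which each $Y_i$ has Lipschitz constant at most $\varepsilon^2$, for the maximum norm on $\mathcal Q$. Its *base points* are $Y_i(0)$. The return map to $\Sigma^-$ acts on both components. On each plaque we choose lifts of the angles $\theta^+$ that are $O(1)$.

### 7.1. One step

For a base point $Y=(E,W)$ and an integer $k\ge1/\varepsilon$, put $\mathcal E_k=\mathcal E(0,2\pi k,W')$, where $\bar S(Y)=(E,W')$.

**Lemma 7.** *Take a plaque with base points in $\mathcal U$. For each component, with base point $Y$, suppose that $\theta^*\in[\pi,3\pi]$ and $k$ satisfy*
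$$|\operatorname{Im}(F_0(Y)e^{i\theta^*})|\ge|F_0(Y)|/10,\tag{17}$$
$$E^*:=E+2\operatorname{Re}(F_0(Y)e^{i\theta^*})\in[-2D,0],\qquad|\mathcal E_k-E^*|\le\varepsilon^{3/2}.$$
*Then a compact part of the plaque returns onto a plaque, with lifted angles in $\mathcal Q+2\pi(k_1,k_2)$. Each new base point satisfies*
$$Y'=\Pi(Y)+O(G^C\varepsilon),\qquad I(Y')=I(Y)+2\operatorname{Re}(F(Y)e^{i\theta^*})+O(\varepsilon^{5/4}).\tag{18}$$

*Proof.* Given $\vartheta'\in\mathcal Q$, by Lemma 4 we must solve
$$E_i^+(\vartheta)=\mathcal E\big(\theta_i^+(\vartheta),\ \vartheta_i'+2\pi k_i,\ W_i^+(\vartheta)\big),\qquad i=1,2.$$
Here $\Delta^{-2/3}=O(D)$. Freeze $F_0$ at the base point. By Proposition 5 and Lemma 4, each equation has the form
$$2\operatorname{Re}(F_0e^{i\vartheta_i})-2\operatorname{Re}(F_0e^{i\theta_i^*})=R_i(\vartheta,\vartheta'),$$
where $R_i=O(\varepsilon^{3/2})$ has Lipschitz constant $O(\varepsilon^{3/2})$ in $\vartheta$ and $O(D^{5/2})$ in $\vartheta'$.

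By (17) and Proposition 6(b), the left side has derivative of modulus $\gtrsim\varepsilon\eta^2$ on a fixed neighbourhood of $\theta_i^*$. The contraction principle gives a solution $\vartheta(\vartheta')=\theta^*+O(\varepsilon^{1/2}\eta^{-2})$, with Lipschitz constant
$$O\big(D^{5/2}/(\varepsilon\eta^2)\big)\le\varepsilon^{5/4}.$$

The functions $Y_i^+(\vartheta)$ have Lipschitz constant $O(G^C\varepsilon)$. The new functions $Y_i'(\vartheta')$ therefore have Lipschitz constant $O(G^C\varepsilon^{9/4})\le\varepsilon^2$. Propositions 5 and 6(a) give (18). $\square$

### 7.2. The first plaque

Fix a real $W$ and choose $k$ with $\mathcal E(0,2\pi k,W)=-D+O(\varepsilon^{3/2})$. For $\vartheta\in\mathcal Q$, take the arc of Lemma 4 with $\theta^-=\vartheta_1+2\pi k$ and $\theta^+=-\vartheta_2$. Its endpoint and the $\mathcal R$-image of its starting point form a plaque. The parameter $\vartheta$ is a bi-Lipschitz coordinate on a piece of the slice $\{W=\text{const}\}$ of $\Sigma^+$.

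We claim that, for an open set of $W$, both base points satisfy $0.9\rho<|x_j|<1.1\rho$. Up to $O(G^CD)$, the two points are related by the map $\iota=\mathcal RA^{-1}=A\mathcal R$ at $E=0$.

Let $Y^*=(0,W^*(0))$. A pericentre passage takes $Y^*$ to $A^{-1}Y^*+O(G^C\varepsilon)$. Reversing it shows that $\Pi(\iota Y^*)=\iota Y^*+O(G^C\varepsilon)$. Since $\iota Y^*=O(G^{-2})$, Lemma 3 gives $\iota Y^*=Y^*+O(G^C\varepsilon)$. By (3), the derivative of $\iota$ is $o(1)$-close to complex conjugation followed by a scalar rotation. The claim follows by taking the first base point near the torus $|x_1|=|x_2|=\rho$.

Fix such a $W$. For each component, let $I_1^0,I_2^0$ be the initial actions. At later base points put
$$X=\big(E+D,\ \eta^3(I_1-I_1^0),\ \eta^3(I_2-I_2^0)\big),\qquad\hat F=(F_0,\eta^3F_1,\eta^3F_2).$$
Initially $X=o(D)$. As long as $|X|\le2D$, the base point stays in $\mathcal U$.

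### 7.3. Ordinary steps

Suppose $|X|\le D/2$. Keep the phases $\theta^*$ that satisfy (17) and
$$2\operatorname{Re}\big((X\cdot\hat F)e^{i\theta^*}\big)\le-|X\cdot\hat F|.$$
They include an interval of length $1/3$. On it $E^*$ sweeps an interval of length $\gtrsim\varepsilon\eta^2$ inside $[-2D,-D/4]$. In this range the $\mathcal E_k$ have spacing $\asymp D^{5/2}$. So each component has at least
$$N_0=\lfloor\varepsilon^{-3/2}\eta^{30}\rfloor$$
admissible values of $k$ divisible by $3$. Keep exactly $N_0$ of them. This gives $N_0^2$ *children*.

The lifted images of different children are at least $2\pi$ apart. In the present range $\partial_{\theta^-}\mathcal E\asymp D^{5/2}$, and $E^+$ is $O(\varepsilon)$-Lipschitz. So on the union of the children the lifted angle map has Lipschitz constant
$$O(\varepsilon/D^{5/2})\le\varepsilon^{-3/2}.\tag{19}$$

If $|X|\ge D/8$ and $v=X/|X|$, then (18) gives
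$$|X'|\le|X|-|v\cdot\hat F|+O(\varepsilon\eta^{11}).$$
Consider $25$ ordinary steps starting from $|X|\ge D/5$. During them $X$ changes by $O(\varepsilon)=o(D)$ and $v$ changes by $O(\eta^{11})$. By Proposition 6(c), at least one step has $|v\cdot\hat F|\ge\varepsilon\eta^{10}/2$. So these steps decrease $|X|$ by at least $\varepsilon\eta^{10}/4$.

Consequently, from $|X|\le D/3$, ordinary steps can be continued forever with $|X|\le D/2$. After a number of steps that depends only on $G$ and $\delta$, they keep $|X|\le D/4$.

### 7.4. Excursions

Suppose $|X|\le D/4$, and put $n_0=\lceil3\eta^{-13}\rceil$. The $m$-th *excursion* consists of $2n_0$ steps with one child each.

In the first $n_0$ steps, let $E^*$ be the point of $[E-|F_0|,E+|F_0|]$ nearest to $0$. In the last $n_0$ steps, let it be the point nearest to $-D$. The corresponding phases satisfy (17). By Lemma 4, a suitable $k\le\lceil\varepsilon^{-3}\rceil$ exists at each step.

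Since $|F_0|\ge\varepsilon\eta^2$, we have $E^*=0$ at step $n_0$. Every $k\ge\varepsilon^{-3}$ is then admissible, and we take $k=\lceil\varepsilon^{-3}\rceil+m$. At this step the third body reaches a distance $\gtrsim m^{2/3}$.

At the end of the excursion $E=-D+o(D)$. The other two coordinates of $X$ have changed by $O(\eta^3n_0\varepsilon)=O(\eta D)$. So $|X|\le D/3$, and ordinary steps can resume.

The angle maps of the $m$-th excursion have a Lipschitz bound that depends on $m$ and $G$ but not on the plaque. Indeed, the orbit arcs involved lie in a compact family, near which the return map is smooth.

### 7.5. Proof of Theorem 1

Alternate long blocks of ordinary steps with excursions. The nested compact sets define a Cantor set $\mathcal K\subset\mathcal Q$.

Each of its points gives a collision-free orbit that crosses $\Sigma^-$ infinitely often in both time directions. Every pericentre passage takes time at least $1$, so the orbit is defined for all time. The binary stays bounded, and the excursions make $r$ unbounded in both directions. So the orbit lies in $OS^-\cap OS^+$.

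Let $L_n\ge1$ be the Lipschitz bound at step $n$; by (19) we take $L_n=\varepsilon^{-3/2}$ at ordinary steps. Make the blocks grow so fast that $n-o(n)$ of the first $n$ steps are ordinary and
$$\log(L_1\cdots L_n)=(1+o(1))\,n\log\varepsilon^{-3/2}.$$

Give all children of a plaque equal mass. Two points whose itineraries differ within the first $n$ steps are at distance at least $(L_1\cdots L_n)^{-1}$. A set of smaller diameter therefore has mass at most $N_0^{-2n+o(n)}$. The mass distribution principle gives, for all $G\ge G(\delta)$,
$$\dim_H\mathcal K\ge\frac{2\log N_0}{\log\varepsilon^{-3/2}}\ge2-41\delta.$$

We now use the slicing inequality [10, Theorem 7.7] in the following form. If $\pi$ is a Lipschitz map to $\mathbb R^k$ and $\dim_H(\mathcal A\cap\pi^{-1}(y))\ge s>0$ for a set of $y$ of positive measure, then $\dim_H\mathcal A\ge s+k$.

Slicing by $W$ shows that $OS^-\cap OS^+$ has codimension at most $41\delta$ in $\Sigma^+$. The invariant set $Z_2=0$, where the node is undefined, has codimension two and may be discarded. Restoring the flow direction, the rotations and the motion of the centre of mass adds smooth factors, so the codimension does not increase.

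This holds for every $G\ge G(\delta)$. Slicing by the length of the angular momentum gives codimension at most $41\delta$ in the energy level. Now let $\delta\to0$. Scaling gives the result on every negative energy level, and slicing by the energy gives it in phase space. $\square$

### 7.6. Proof of Theorem 2

To make one time direction bounded, use $k=\lceil\varepsilon^{-3}\rceil$ in that component at step $n_0$ of every excursion. By Lemma 4, $r$ stays bounded in that direction. The dimension estimate is unchanged, which settles $B^-\cap OS^+$.

For capture, start from any circle $Y=\text{const}$ in $\Sigma^-$ with $\varepsilon^2<E<2\varepsilon^2$ and $0.9\rho<|x_j|<1.1\rho$. By (4), $E$ changes by $O(\varepsilon^{80})$ along each backward orbit. Since $\chi>0$, the decreasing quantity $|p|$ stays $\gtrsim\varepsilon$. So these orbits lie in $HE^-$.

Apply the construction with a single component, beginning with the second half of an excursion. On each circle it gives a set of dimension at least $1-21\delta$, contained in $OS^+$ or in $B^+$ as we choose. Slice by $Y$ and conclude as before. $\square$

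## References

1. V. M. Alekseev, *Final motions in the three-body problem and symbolic dynamics*, Russian Math. Surveys 36 (1981).
2. M. Capiński, M. Gidea, *Arnold diffusion, quantitative estimates and stochastic behavior in the three-body problem*, arXiv:1812.03665.
3. J. De Simoi, *Stability and instability results in a model of Fermi acceleration*, arXiv:0803.1192.
4. D. Dolgopyat, *Bouncing balls in non-linear potentials*, Discrete Contin. Dyn. Syst. 22 (2008).
5. M. Garrido, P. Martín, J. Paradela, *Parabolic saddles and Newhouse domains in Celestial Mechanics*, arXiv:2411.02761.
6. A. Gorodetski, V. Kaloshin, *On the Hausdorff dimension of oscillatory motions in three-body problems*, arXiv:2610.25750.
7. M. Guardia, P. Martín, J. Paradela, T. M. Seara, *Hyperbolic dynamics and oscillatory motions in the 3 Body Problem*, arXiv:2207.14351.
8. M. Guardia, P. Martín, T. M. Seara, *Oscillatory motions for the restricted planar circular three body problem*, Invent. Math. 203 (2016).
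9. M. Guardia, J. Paradela, *Partially hyperbolic dynamics in the 3-body problem*, arXiv:2512.02133.
10. P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.
11. R. Moeckel, *Symbolic dynamics in the planar three-body problem*, Regul. Chaotic Dyn. 12 (2007).
12. A. I. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).
13. K. Sitnikov, *The existence of oscillatory motions in the three-body problem*, Soviet Physics Dokl. 5 (1960).
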